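\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\bX{\mathbf{X}}
\def\bx{\mathbf{x}}

\begin{document}

\title[Selection in Gaussian turbulence]{Wong--Zakai approximation and selection theorem for passive transport in Gaussian turbulence with Kolmogorov scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Transport equation, Wong--Zakai approximation, vanishing diffusivity, selection principle, Gaussian velocity field}
\subjclass[2020]{35R60, 60H15, 76F25}

\begin{abstract}
We study the equation $\partial_t\theta+u\cdot\nabla\theta=0$ on $\bT^d$, where $u$ is the divergence-free Gaussian field with spatial H\"older exponent $\alpha\in(0,1)$ whose Fourier mode $k$ has correlation time of order $|k|^{-z}$. We prove that the equation has exactly one bounded adapted solution and that nonanticipating regularizations converge to it in probability. Moreover, for almost every realization of $u$, the vanishing diffusivity limit exists and equals this solution. The results hold if $\alpha+z>1$, and also on the critical line $\alpha+z=1$ if $d\ge3$ and $\alpha>1/(d+1)$. In particular, they cover the Kolmogorov point $d=3$, $\alpha=1/3$, $z=2/3$, with no smallness condition. The proof combines an adapted change of the noise with an integration by parts along trajectories.
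\end{abstract}

\maketitle

\section{Introduction}

The theorem of E. Wong and M. Zakai \cite{WZ} says that a differential equation driven by a smoothed Wiener process has a limit when the smoothing is removed, and it identifies the limit. One can ask the same question when the roughness is in space. Let $u$ be a continuous divergence-free vector field. Consider the transport equation
\begin{equation}\label{1.1}
\partial_t\theta+u\cdot\nabla\theta=0,\quad \theta(0)=\theta_0,
\end{equation}
and its regularizations
\begin{equation}\label{1.2}
\partial_t\theta_n+u_n\cdot\nabla\theta_n=\kappa_n\Delta\theta_n,\quad \theta_n(0)=\theta_0,
\end{equation}
where $u_n\to u$ and $\kappa_n\to0$. If $u$ is only H\"older continuous, then \eqref{1.1} may have many solutions. The selection problem asks whether \eqref{1.2} singles out one of them.

For a general field the answer is negative. See \cite{DG} for the smoothing of bounded fields, and \cite{CCS} for H\"older fields, where vanishing diffusivity fails as well. For Kraichnan's Gaussian field, which is white in time, the answer is positive. Y. Le Jan and O. Raimond \cite{LR} constructed a canonical solution by Wiener chaos expansion (see also \cite{Ma}). That method depends on the absence of time correlations.

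Here we consider the standard Gaussian model with time correlations (see \cite{CGHKV}, and \cite{MM} for a recent numerical study). The field $u$ is centered Gaussian on $[0,T]\times\bT^d$, and
\begin{equation}\label{1.3}
E\,u(t,x)\otimes u(s,y)=c_1\sum_{k\in\mathbb Z^d\setminus\{0\}}\frac{e^{-c_2|k|^z|t-s|}}{|k|^{d+2\alpha}}\,\Pi_k\,e^{ik\cdot(x-y)}.
\end{equation}
The constants $c_1,c_2>0$ are arbitrary, and $\Pi_k$ is the orthogonal projection onto $k^\perp$. An eddy of size $\ell$ has correlation time $\ell^z$ and turnover time $\ell^{1-\alpha}$. The two times are comparable at all scales when $\alpha+z=1$. Kolmogorov's theory corresponds to the point $\alpha=1/3$, $z=2/3$ of this line.

We solve the selection problem for \eqref{1.3} above this line and, in dimensions $d\ge3$, on the part of the line where $\alpha>1/(d+1)$. We also construct the corresponding measure on the solutions of $\dot X=u(t,X)$ and show that it does not depend on the regularization.

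The closest earlier results known to us are due to A. Fannjiang, T. Komorowski and S. Peszat \cite{FKP}, \cite{KP}. They derived a stochastic equation for the field seen from the particle. With it they identified the law of one trajectory, averaged over the field, under conditions that require fast decorrelation of the small scales. In \cite{KP} it is also shown that smoothing and vanishing diffusivity lead to the same averaged law. Thus the idea of the moving frame is theirs, and our one-particle statement for $\alpha+z>1$ overlaps with their work. As far as we know, those results do not reach the Kolmogorov point, and they give neither convergence for a fixed realization of $u$ nor uniqueness for \eqref{1.1}.

More recently, M. Colombo, E. Hess-Childs and K. Rowan \cite{CHR} proved almost sure uniqueness of trajectories, away from zeros, for autonomous multiscale random fields with H\"older exponent above $1/2$. They have companion results for fields that decorrelate in time, and examples of nonuniqueness below the threshold. The renormalization property for certain autonomous random fields was proved in \cite{BBDM}. In the opposite direction, anomalous dissipation and Richardson dispersion were established in \cite{FM} for a model in which small eddies are carried by large ones. Anomalous regularization was established in \cite{ABK} for frozen fields of negative regularity.

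Our argument does not go through uniqueness of trajectories, which is expected to fail for fields as rough as Kolmogorov's. We do not decide whether the selected measure is a point mass; the theorems hold in either case. We do not treat the region $\alpha+z<1$ or the remaining part of the critical line.

The proof uses two devices analogous to those by which T. Yastrzhembskiy \cite{Y}, following V. Mackevi\v cius \cite{M85}, \cite{M86}, obtained Wong--Zakai and support theorems for semilinear SPDEs. The first device identifies a law through an adapted change of the noise that leads to a uniquely solvable equation. In \cite{Y} the change is a Girsanov shift. Here we translate the noise of each scale by the position of the particle, once in every correlation time. In the new equation the scale $\ell$ feels only increments of the path over times of order $\ell^z$, so it contributes about $\ell^{\alpha-1+z}$ to the Lipschitz constant. The sum over dyadic scales converges if $\alpha+z>1$ and diverges on the critical line.

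There we use the second device: as in \cite{Y}, a large factor with a small primitive is integrated by parts. Our factor is the velocity gradient along the path. Its primitive is small because a moving particle crosses many eddies of size $\ell$ in time $\ell^z$. This averaging by sweeping is also the mechanism of \cite{CHR}, and the use of such primitives in H\"older norms is in the spirit of \cite{CG}. Finally, we carry out the construction for two particles at once. This gives second moments, and hence convergence for a fixed realization of the field.

\section{Statement of the main results}

\textit{Basic notations and definitions.}
Fix $T>0$. Functions on $\bT^d=\bR^d/(2\pi\mathbb Z)^d$ are identified with periodic functions on $\bR^d$, and $|x|_*$ is the distance from $x$ to $(2\pi\mathbb Z)^d$. We set $\cC=C([0,T],\bR^d)$. For a function $f$ of time, $f_{[t]}$ is its restriction to $[0,t]$. We write $(\cdot,\cdot)$ for the scalar product of $L_2(\bT^d)$ and $\pi(F)$ for $\int F\,d\pi$. Constants $N$ may depend on the parameters of the model, on $T$, and on exponents and data that have been fixed. They never depend on the scale or on the regularization.

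By Kolmogorov's continuity theorem, for any positive $a<\alpha$ and $b<\min(\alpha/z,1/2)$ there is a random variable $K$ with all moments such that
\begin{equation}\label{2.1}
|u(t,x)|\le K,\quad |u(t,x)-u(s,y)|\le K(|x-y|^a+|t-s|^b).
\end{equation}
Let $(\cF_t)$ be a complete filtration to which $u$ is adapted and such that
\begin{equation}\label{2.2}
E[G(u)\,|\,\cF_t]=E[G(u)\,|\,u_{[t]}]
\end{equation}
for all bounded measurable $G$. The filtration generated by $u$ is an example. We put $\cF_t=\cF_T$ for $t>T$.

\begin{definition}
An \emph{adapted solution} of \eqref{1.1} is a function $\theta\in L_\infty(\Omega\times[0,T]\times\bT^d)$ such that, for every smooth $\phi$, the process $(\theta(t),\phi)$ is continuous and $\cF_t$-adapted, and a.s.
$$
(\theta(t),\phi)=(\theta_0,\phi)+\int_0^t(\theta(s),u(s)\cdot\nabla\phi)\,ds,\quad t\le T.
$$
\end{definition}

\begin{definition}
Let $m\in\{1,2\}$, and let $\bX=(X^i)_{i\le m}$ be continuous $\bR^d$-valued processes defined on some probability space together with a copy of $u$. We call $\bX$ \emph{causal} if $\bX_0$ is independent of $u$ and, for each $t$, the conditional law of $\bX_{[t]}$ given $u$ depends only on $u_{[t]}$. It is a \emph{causal solution} if, in addition, $\dot X^i_t=u(t,X^i_t)$ for all $i$ and $t$.
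\end{definition}

\begin{definition}\label{def approx}
Let $\nu$ be a probability measure on $\bR^d$. Random probability measures $\pi_n$ on $\cC$ form a \emph{causal approximation} with initial law $\nu$ if
\begin{enumerate}
\item[(a)] the law of $\gamma_0$ under $\pi_n$ is nonrandom and converges weakly to $\nu$;
\item[(b)] for some numbers $\tau_n\to0$, the law of $\gamma_{[t]}$ under $\pi_n$ is $\cF_{t+\tau_n}$-measurable for each $t$;
\item[(c)] for each $\eta>0$,
$$
E\,\pi_n\Big(\sup_{t\le T}\Big|\gamma_t-\gamma_0-\int_0^tu(s,\gamma_s)\,ds\Big|>\eta\Big)\to0.
$$
\end{enumerate}
\end{definition}

\begin{remark}
The definition covers mollification of $u$ in space and time, small Brownian noise, Euler schemes, and their combinations. The approximating dynamics need not be incompressible or Markovian.
\end{remark}

\textit{Assumptions.}
Throughout, $d\ge2$, $\alpha\in(0,1)$, and one of the following holds.

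$(A1)$ $\alpha+z>1$.

$(A2)$ $\alpha+z=1$, $d\ge3$, and $\alpha>1/(d+1)$.

\noindent The Kolmogorov point in dimension three satisfies $(A2)$.

\medskip
\textit{Statement of the main results.}
The first theorem concerns the scalar. We denote by $\theta^\kappa$ the solution of \eqref{1.2} with $u_n=u$ and $\kappa_n=\kappa>0$.

\begin{theorem}\label{thm 1}
Let $s>0$.

$(i)$ For every $\theta_0\in L_\infty(\bT^d)$, equation \eqref{1.1} has a unique adapted solution $\theta$. It is adapted to the filtration of $u$.

$(ii)$ Let $u_n$ be continuous divergence-free random fields that converge to $u$ uniformly in probability, and let $u_n(t)$ be $\cF_{t+\tau_n}$-measurable, where $\tau_n\to0$. Let $0\le\kappa_n\to0$, and assume that $u_n$ is Lipschitz in $x$ whenever $\kappa_n=0$. Then the bounded solutions of \eqref{1.2} satisfy $\theta_n\to\theta$ in $C([0,T],H^{-s}(\bT^d))$ in probability.

$(iii)$ With probability one, for all $\theta_0\in L_\infty(\bT^d)$ simultaneously,
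$$
\lim_{\kappa\downarrow0}\ \sup_{t\le T}\|\theta^\kappa(t)-\theta(t)\|_{H^{-s}}=0.
$$
\end{theorem}

The second theorem concerns the trajectories.

\begin{theorem}\label{thm 2}
There are probability measures $\mu_x(u,\cdot)$ on $\cC$, measurable in $(x,u)$, such that the measures $\mu_\nu=\int\mu_x(u,\cdot)\,\nu(dx)$ have the following properties.

$(i)$ For every $\nu$ there is a causal solution $X$ with $m=1$ and $X_0\sim\nu$. The conditional law of any such solution given $u$ is $\mu_\nu$.

$(ii)$ Let $\pi_n$ be a causal approximation with initial law $\nu$, and let $F$ be bounded and continuous on $\cC$. Then $E\,G(u)\pi_n(F)\to E\,G(u)\mu_\nu(F)$ for every bounded measurable $G$. If $\nu$ is absolutely continuous, then $\pi_n(F)\to\mu_\nu(F)$ in $L_2(\Omega)$.

$(iii)$ Let $\nu$ be absolutely continuous and $s\in(0,T)$. Then a.s., under $\mu_\nu$, the conditional law of $\gamma_{s+\cdot}$ given $\gamma_{[s]}$ is $\mu^s_{\gamma_s}$. Here $\mu^s$ is the family associated with the field $u(s+\cdot)$ on $[0,T-s]$.
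\end{theorem}

The solution in Theorem \ref{thm 1} is given by
\begin{equation}\label{2.3}
(\theta(t),\phi)=\int_{[0,2\pi)^d}\theta_0(x)\int\phi(\gamma_t)\,\mu_x(u,d\gamma)\,dx.
\end{equation}

Both theorems rest on a uniqueness result for one or two particles. We call a $C^1$ path $\bX$ \emph{regular} if it meets two conditions: when $m=2$, we have $|X^1_t-X^2_t|_*>0$ for all $t$; under $(A2)$, we have $\dot X^i_t\ne0$ for all $i$ and $t$.

\begin{theorem}\label{thm 3}
Let $(u,\bX)$ and $(\tilde u,\tilde\bX)$ be causal solutions with the same $m$ and the same initial law. If $\bX$ is a.s. regular, then $(u,\bX)$ and $(\tilde u,\tilde\bX)$ have the same law.
\end{theorem}

\section{Auxiliary results}

Take a smooth even function $\psi$ supported in $\{1/2\le|k|\le2\}$ such that $\sum_{j\ge0}\psi^2(2^{-j}k)=1$ for $|k|\ge1$. Put $\ell_j=2^{-j}$ and, for $t\ge0$,
$$
\Phi_j(t,x)=\Big(\frac{2c_1c_2}{(2\pi)^d}\Big)^{1/2}\sum_k\psi(\ell_jk)|k|^{(z-d)/2-\alpha}e^{-c_2|k|^zt}\,\Pi_ke^{ik\cdot x}.
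$$
Let $W_j$ be independent $\bR^d$-valued white noises on $(-\infty,T]\times\bT^d$, and set
$$
u_j(t,x)=\int_{-\infty}^t\int_{\bT^d}\Phi_j(t-s,x-y)\,W_j(ds,dy).
$$
Then $\sum_ju_j$ converges uniformly a.s. and has covariance \eqref{1.3}. We refer to $u_j$ as the shell $j$, and we write $\ell$ for $\ell_j$ when $j$ is clear.

We fix a small $\delta>0$ depending only on $d,\alpha,z$. For a large integer $J$ and $j\ge J$, define
\begin{gather*}
\lambda=2^{-J},\quad \rho=\lambda^{\min(z,1)-2\delta},\quad L=\lambda^{-\delta/2},\quad \Lambda=\lambda^{\alpha-1-2\delta},\\
T_j=\ell_j^{z-\delta},\quad h=h_j=\ell_j^{1-\alpha/8},\quad u^<=\sum_{j<J}u_j.
\end{gather*}
For $J$ large and $j\ge J$ we have
\begin{equation}\label{3.1}
2LT_j\le\rho/2,\quad \ell_j/\rho\le\ell_j^{2\delta},\quad Lh_j\le1.
\end{equation}

For $j\ge J$, cut $(-\infty,T]$ into the windows $(-\infty,0)$, $[0,T_j)$, $[T_j,2T_j),\dots$ A \emph{piece} $p$ consists of a shell $j\ge J$ and one of its windows $I_p$. Let $t_p$ be the left end of $I_p$, with $t_p=0$ for the first window. At time $t\in[0,T]$ the piece is \emph{young} if $t_p\le t<t_p+2T_j$, and \emph{old} if $t\ge t_p+2T_j$. The shell $j$ has at most $N/T_j$ pieces, and at most three of them are young at any time.

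If $m=2$, take a smooth function $\vartheta$ on $\bT^d$ that equals $\pi/2$ for $|y|_*\le\rho$, vanishes for $|y|_*\ge2\rho$, and satisfies $|\nabla^n\vartheta|\le N\rho^{-n}$. For $\bx=(x^1,x^2)$ set
$$
\chi^1_\bx(y)=\cos\vartheta(y-x^2),\quad \chi^2_\bx(y)=\sin\vartheta(y-x^2).
$$
If $m=1$, set $\chi^1_\bx=1$. Given independent white noises $B=(B^l_j)$, $l\le m$, $j\ge J$, define
\begin{equation}\label{3.2}
G^i_p(t,\zeta,\bx)=\sum_{l\le m}\int_{I_p\cap(-\infty,t]}\int_{\bT^d}\Phi_j(t-s,x^i+\zeta-x^l-y)\,\chi^l_\bx(x^l+y)\,B^l_j(ds,dy).
\end{equation}
We use versions of these Gaussian fields that are continuous together with their derivatives in $(\zeta,\bx)$. They are measurable functions of $B$.

\begin{lemma}\label{lem change}
Let $\bX$ be causal. One can realize $(u,\bX)$ together with $u^<$ and independent white noises $B$ so that $\bX_0$, $u^<$, $B$ are independent and, a.s., for all $i,t,y$,
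\begin{equation}\label{3.3}
u(t,y)=u^<(t,y)+\sum_pG^i_p(t,y-X^i_{t_p},\bX_{t_p}).
\end{equation}
\end{lemma}

\begin{proof}
Realize $u$ as $\sum_ju_j$, and take independent copies $W'_j$ of the noises. Sample $\bX$ from its conditional law given $u$, using further independent randomness. Put $\bX_t=\bX_0$ for $t<0$, and let $\cH_t$ be generated by $\bX$ and all the noises up to time $t$. By causality, the conditional law of the past of $\bX$ given all the noises depends only on their past. Hence the increments of the noises after $t$ are independent of $\cH_t$.

Let $m=2$. For $s\in I_p$ and $\bx=\bX_{t_p}$, put
\begin{align*}
B^1_j(ds,dy)&=(\chi^1_\bx W_j+\chi^2_\bx W'_j)(ds,x^1+dy),\\
B^2_j(ds,dy)&=(\chi^2_\bx W_j-\chi^1_\bx W'_j)(ds,x^2+dy).
\end{align*}
If $m=1$, put $B^1_j(ds,dy)=W_j(ds,x^1+dy)$. For fixed $\bx$ these transformations are orthogonal, and $\bX_{t_p}$ is $\cH_s$-measurable for $s\in I_p$. By L\'evy's theorem, the $B^l_j$ and the $W_j$ with $j<J$ are independent white noises whose increments after $t$ are independent of $\cH_t$. Letting $t\to-\infty$, we see that they are independent of $\bX_0$.

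On $I_p$ the inverse transformation gives
$$
W_j(ds,dy)=\sum_l\chi^l_\bx(y)\,B^l_j(ds,dy-x^l).
$$
We insert this into the definition of $u_j$. The parameter $\bX_{t_p}$ is independent of the noise on $I_p$, so it may be substituted into \eqref{3.2} after the integration. This proves \eqref{3.3} shell by shell for fixed $(t,y)$, and then for all $(t,y)$ by continuity.
\end{proof}

The next lemma is proved in Appendix A.

\begin{lemma}\label{lem bounds}
There are events $\Omega_J$, determined by $(u^<,B)$, such that $P(\Omega_J^c)\le N(q)\lambda^q$ for every $q$ and the following bounds hold on $\Omega_J$. They hold for all $i$, all $t\in[0,T]$, all $\zeta,\bx$, and all pieces $p$, where $j$ is the shell of $p$.

$(i)$ $|\nabla u^<|\le\lambda^{\alpha-1-\delta}$, and $|\nabla^n_\zeta G^i_p|\le\ell^{\alpha-n-\delta}$ for $n=0,1,2$.

$(ii)$ If $p$ is old at time $t$, then $|G^i_p|+|\nabla_\zeta G^i_p|+|\nabla_\bx G^i_p|\le\ell T_j$.

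$(iii)$ If $m=2$, $|x^1-x^2|_*\ge3\rho$ and $|\zeta|\le\rho/2$, then $|\nabla_\bx G^i_p|\le\ell$. If $m=1$, then $\nabla_\bx G^i_p=0$.

$(iv)$ If $(2L)^{-1}\le|v|\le L$ and $t+h\le T$, then
$$
\Big|\int_t^{t+h}\nabla_\zeta G^i_p(r,\zeta+(r-t)v,\bx)\,dr\Big|\le\ell^{\alpha-1-2\delta}\sqrt{h\ell}.
$$
\end{lemma}

By \eqref{3.3}, a causal process with $\dot X^i_t=u(t,X^i_t)+e^i_t$ satisfies the delay equation
\begin{equation}\label{3.4}
\dot X^i_t=u^<(t,X^i_t)+\sum_pG^i_p(t,X^i_t-X^i_{t_p},\bX_{t_p})+e^i_t.
\end{equation}
We now show that this equation is stable. Put $\beta=\alpha/(3\max(1,z))$. By \eqref{2.1}, the velocity of any causal solution belongs to $C^\beta[0,T]$.

\begin{lemma}\label{lem stab}
The following holds on $\Omega_J$ for all large $J$. Let $\bX$ and $\tilde\bX$ be $C^1$ paths with the same starting point that satisfy \eqref{3.4} with errors $e$ and $\tilde e$. Assume that
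$$
\cE:=\sup|e|+\sup|\tilde e|\le\exp(-2\Lambda T),
$$
and that the velocities of both paths have $C^\beta$ norm at most $L$. If $m=2$, assume that $|X^1_t-X^2_t|_*\ge4\rho$ for all $t$. Under $(A2)$, assume that for at least one of $\bX,\tilde\bX$ all the particles have speed at least $1/L$ at all times. Then
$$
\|\bX-\tilde\bX\|_{C^1}\le N\cE^{\alpha/4}.
$$
\end{lemma}

\begin{proof}
Put $D=\bX-\tilde\bX$ and $|D|=\max_i|D^i|$. Let $t_1$ be the largest time in $[0,T]$ such that $|D|\le\rho/2$ and $|\dot D|\le(2L)^{-1}$ on $[0,t_1]$. It is positive, since $D_0=0$ and $|\dot D_0|\le\cE$. Let $\varepsilon=0$ under $(A1)$ and $\varepsilon=\alpha/32$ under $(A2)$. Define
$$
[D]=\sup\Big\{e^{-\Lambda t}\frac{|D_t-D_s|}{(t-s)^{1-\varepsilon}}:\ 0\le s<t\le t_1,\ t-s\le1/\Lambda\Big\}.
$$
Fix $s,t$ as in this supremum, and put $M=e^{\Lambda t}[D]$. Summing increments over steps of length $1/\Lambda$, we get, for $r,r'\in[0,t]$,
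\begin{equation}\label{3.5}
|D_r|\le2M\Lambda^{\varepsilon-1},\quad |D_r-D_{r'}|\le2M|r-r'|^{1-\varepsilon}.
\end{equation}

\textit{Step 1.}
We subtract the two equations for the particle $i$ at a time $r\le t$. Write $\zeta_p(r)=X^i_r-X^i_{t_p}$, and define $\tilde\zeta_p$ likewise. By Lemma \ref{lem bounds} $(i)$ and $(ii)$, the field $u^<$ and the old pieces contribute at most $N\lambda^{\alpha-1-\delta}\sup_{[0,r]}|D|$.

In each young piece we replace the last argument $\tilde\bX_{t_p}$ by $\bX_{t_p}$. By \eqref{3.1} we have $|\tilde\zeta_p(r)|\le\rho/2$. If $m=2$, the segment between $\tilde\bX_{t_p}$ and $\bX_{t_p}$ lies in $\{|x^1-x^2|_*\ge3\rho\}$. So by $(iii)$ all these replacements together cost at most $N\sup_{[0,r]}|D|$. Thus
\begin{equation}\label{3.6}
\Big|\dot D^i_r-\sum_{p\text{ young at }r}A_p(r)\Delta_p(r)\Big|\le N\lambda^\delta\Lambda\sup_{[0,r]}|D|+\cE,
\end{equation}
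where $\Delta_p(r)=D^i_r-D^i_{t_p}$ and
$$
A_p(r)=\int_0^1\nabla_\zeta G^i_p\big(r,\xi\zeta_p(r)+(1-\xi)\tilde\zeta_p(r),\bX_{t_p}\big)\,d\xi.
$$
By \eqref{3.5} and $t-s\le1/\Lambda$, the integral of the right side of \eqref{3.6} over $[s,t]$ is at most $(N\lambda^\delta M+\cE)(t-s)^{1-\varepsilon}$.

\textit{Step 2.}
Let $S_j$ be the integral over $[s,t]$ of the terms $A_p\Delta_p$ of the shell $j$ in \eqref{3.6}. We claim that, for some $c>0$,
\begin{equation}\label{3.7}
|S_j|\le N\ell_j^cM(t-s)^{1-\varepsilon}.
\end{equation}
For young pieces,
\begin{equation}\label{3.8}
|A_p|\le\ell^{\alpha-1-\delta},\quad |\Delta_p|\le4MT_j^{1-\varepsilon}.
\end{equation}
Under $(A1)$ this already gives \eqref{3.7}, with $c=\alpha+z-1-2\delta$.

Assume $(A2)$, so that $\beta=\alpha/3$. Let $I=[r_0,r_0+h]\subset[s,t]$ be an interval on which $p$ is young. For each $\xi$, the velocity $v$ of $\xi\zeta_p+(1-\xi)\tilde\zeta_p$ at $r_0$ satisfies $(2L)^{-1}\le|v|\le L$. On $I$ this path stays within $Lh^{1+\beta}$ of its tangent line. Note that
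$$
\sqrt{\ell/h}=\ell^{2\varepsilon},\quad h^{1+\beta}/\ell\le\ell^{\alpha/6}\le\ell^{2\varepsilon},\quad L\le\ell^{-\delta}.
$$
Hence, by $(iv)$ and by $(i)$ with $n=2$, the mean $\bar A$ of $A_p$ over $I$ satisfies
$$
|\bar A|\le2\ell^{\alpha-1-2\delta+2\varepsilon}.
$$
The primitive of $A_p-\bar A$ that vanishes at $r_0$ also vanishes at $r_0+h$. So integration by parts produces no boundary terms, and only the increments of $\Delta_p$ remain:
$$
\int_IA_p\Delta_p\,dr=\bar A\int_I\Delta_p\,dr+\int_I(A_p-\bar A)\big(\Delta_p(r)-\Delta_p(r_0)\big)\,dr.
$$
By \eqref{3.5} and \eqref{3.8},
\begin{equation}\label{3.9}
\Big|\int_IA_p\Delta_p\,dr\Big|\le NMh\,\ell^{\alpha-1-2\delta}\big(\ell^{2\varepsilon}T_j^{1-\varepsilon}+h^{1-\varepsilon}\big).
\end{equation}

For each piece of the shell, cut $[s,t]\cap[t_p,t_p+2T_j)$ into intervals of length $h$ and one shorter remainder. The full intervals have total length at most $3(t-s)$. At most $N(1+(t-s)/T_j)$ pieces occur, so the remainders have total length at most
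$$
N\min(h,t-s)+N(t-s)h/T_j.
$$
We use \eqref{3.9} on the full intervals and \eqref{3.8} on the remainders. Since $h/T_j\le\ell^{7\alpha/8}\le1$, we obtain
$$
|S_j|\le NM\ell^{\alpha-1-2\delta}T_j^{1-\varepsilon}\Big\{\min(h,t-s)+(t-s)\big(\ell^{2\varepsilon}+(h/T_j)^{1-\varepsilon}\big)\Big\}.
$$
Now $\alpha-1=-z$, so $\ell^{\alpha-1-2\delta}T_j^{1-\varepsilon}\le\ell^{-\varepsilon z-3\delta}$. Also
$$
\min(h,t-s)\le h^\varepsilon(t-s)^{1-\varepsilon},\quad (h/T_j)^{1-\varepsilon}\le\ell^{2\varepsilon}\le h^\varepsilon=\ell^{\varepsilon z+7\alpha\varepsilon/8}.
$$
This proves \eqref{3.7} with $c=7\alpha\varepsilon/8-3\delta$, which is positive for small $\delta$.

\textit{Step 3.}
Summing over $j\ge J$ and taking the supremum over $s,t$, we get
$$
[D]\le N(\lambda^\delta+\lambda^c)[D]+\cE.
$$
Hence $[D]\le2\cE$ for large $J$. By \eqref{3.5},
$$
R:=\sup_{[0,t_1]}|D|\le4e^{\Lambda T}\cE\le4\cE^{1/2}.
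$$
Each $A_p\Delta_p$ is a difference of two values of $G^i_p$. So by $(i)$ it is at most $2\min(\ell^{\alpha-\delta},\ell^{\alpha-1-\delta}R)$. Then \eqref{3.6} gives, on $[0,t_1]$,
$$
|\dot D|\le NR^{\alpha-\delta}+N\Lambda R+\cE\le N\cE^{\alpha/4}.
$$
Here we used $\delta\le\alpha/2$ and $\Lambda\cE^{1/4}\le N$. Finally, $N\cE^{\alpha/4}\le N\exp(-\alpha\Lambda T/2)$ is less than both $\rho/2$ and $(2L)^{-1}$ for large $J$. Therefore $t_1=T$.
\end{proof}

\begin{lemma}\label{lem limit}
Let $\pi_n$ be a causal approximation with initial law $\nu$. Let $\bX^n$ consist of $m$ paths that, given $\omega$, are independent with law $\pi_n$. Then the laws of $(u,\bX^n)$ are tight, and every limit $(u,\bX)$ is a causal solution with initial law $\nu^{\otimes m}$. Along the corresponding subsequence,
\begin{equation}\label{3.10}
E\,G(u)F(\bX^n)\to E\,G(u)F(\bX)
\end{equation}
for all bounded measurable $G$ and bounded continuous $F$.
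\end{lemma}

\begin{proof}
By (c) and \eqref{2.1}, the uniform distance from $\bX^n$ to a $K$-Lipschitz path tends to zero in probability. Together with (a), this gives tightness. The supremum in (c) is a continuous function of $(u,\gamma)$, so every limit solves the differential equation.

The law of $u$ does not depend on $n$. Hence \eqref{3.10} extends from continuous to measurable $G$ by approximation in $L_1$. By (a), $\bX_0$ has law $\nu^{\otimes m}$ and is independent of $u$.

Let $s<t$, and let $F$ depend only on the paths up to time $s$. For large $n$, (b) and \eqref{2.2} give
$$
E\,G(u)F(\bX^n)=E\big(E[G(u)\,|\,u_{[t]}]\,F(\bX^n)\big).
$$
We let $n\to\infty$ and then $s\uparrow t$. This proves that $\bX$ is causal.
\end{proof}

The avoidance arguments in the next lemma and in the proof of Theorem \ref{thm 2} follow an idea of M. Aizenman \cite{A}.

\begin{lemma}\label{lem zero}
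There is an a.s. regular causal solution with $m=1$ and $X_0=0$.
\end{lemma}

\begin{proof}
Let $Y^n_t(x)$ be the flows of spatial mollifications of $u$. The point masses at $Y^n(0)$ form a causal approximation. Let $X$ be a limit given by Lemma \ref{lem limit}. Under $(A1)$ there is nothing more to prove, so assume $(A2)$.

The law of $u$ is translation invariant, and $Y^n_t$ preserves the Lebesgue measure of $\bT^d$. Hence, for bounded continuous $g$,
$$
E\,g\big(u(t,Y^n_t(0))\big)=(2\pi)^{-d}E\int_{\bT^d}g\big(u(t,Y^n_t(x))\big)\,dx=E\,g(u(0,0)).
$$
So $\dot X_t=u(t,X_t)$ is a nondegenerate Gaussian vector whose law does not depend on $t$. In particular, $P(|\dot X_t|\le r)\le Nr^d$.

By $(A2)$ we have $\alpha/z=\alpha/(1-\alpha)>1/d$ and $1/2>1/d$. So we can choose $a,b$ in \eqref{2.1} and a number $H$ such that
$$
1/d<H<\min(a/(1-a),b).
$$
Suppose that $\dot X_{t_0}=0$, and let $V=\sup_{|t-t_0|\le\tau}|\dot X_t|$. By \eqref{2.1} we have $V\le K((\tau V)^a+\tau^b)$, and hence $V\le\tau^H$ for small $\tau$. Thus, if $\dot X$ has a zero, the set $\{t:|\dot X_t|\le\tau^H\}$ has measure at least $\tau$ for all small $\tau$. Its expected measure is at most $N\tau^{dH}=o(\tau)$. By Fatou's lemma, $\dot X$ a.s. has no zeros.
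\end{proof}

\section{Proof of the main results}

We use the following coupling, as in the Yamada--Watanabe theorem (see \cite{YW}, \cite{K}). Let $(u,\bX)$ and $(\tilde u,\tilde\bX)$ be causal with the same initial law, and fix $J$. The triples $(\bX_0,u^<,B)$ that Lemma \ref{lem change} provides for them have the same law. So we can realize both on one probability space with a common triple, by taking them conditionally independent given the triple. We call this the $J$-\emph{coupling}.

\medskip
\textit{Proof of Theorem \ref{thm 3}.}
In the $J$-coupling both paths solve \eqref{3.4} with zero error. Since $\bX$ is regular, $\rho\to0$ and $L\to\infty$, the hypotheses of Lemma \ref{lem stab} hold with probability tending to one as $J\to\infty$. When they hold, we have $\bX=\tilde\bX$, and then $u=\tilde u$ by \eqref{3.3}. So the total variation distance between the two laws is zero. \qed

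\medskip
\textit{Proof of Theorem \ref{thm 2}.}

\textit{Step 1.}
Let $\mu_0(u,\cdot)$ be the conditional law, given $u$, of the solution from Lemma \ref{lem zero}. Define $\mu_x(u,\cdot)$ as the image of $\mu_0(u(\cdot,x+\cdot),\cdot)$ under $\gamma\mapsto x+\gamma$. By translation invariance and Fubini's theorem, a path with conditional law $\mu_\nu$ is an a.s. regular causal solution with initial law $\nu$. Theorem \ref{thm 3} now gives $(i)$. Together with Lemma \ref{lem limit}, it also gives the first assertion of $(ii)$.

\textit{Step 2.}
Let $\nu_0$ be the uniform distribution on $[0,2\pi)^d$. The flows $Y^n$ preserve the Lebesgue measure. So by Step 1, a.s. the point $\gamma_t$ is uniformly distributed on $\bT^d$ under $\mu_{\nu_0}$. This holds for each $t$, and then for all $t$ by continuity.

Let $X^1,X^2$ be conditionally independent given $u$, each with law $\mu_\nu$. This pair is a causal solution. First let $\nu$ have a bounded density on $[0,2\pi)^d$. Then, given $u$, the difference $X^1_t-X^2_t$ has a density on $\bT^d$ bounded by $N$. If $\min_t|X^1_t-X^2_t|_*\le r$, then $|X^1_t-X^2_t|_*\le2r$ on a set of times of measure at least $\min(T,r/(2K))$. Hence
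\begin{equation}\label{4.1}
P\big(\min_t|X^1_t-X^2_t|_*\le r\big)\le Nr^{d-1},\quad r\le1.
\end{equation}
In particular, the pair is a.s. regular. By periodicity and absolute continuity, this remains true for every absolutely continuous $\nu$.

For such $\nu$, Lemma \ref{lem limit} with $m=2$ and Theorem \ref{thm 3} give $E\,\pi_n(F)^2\to E\,\mu_\nu(F)^2$. Step 1 with $G=\mu_\nu(F)$ gives $E\,\pi_n(F)\mu_\nu(F)\to E\,\mu_\nu(F)^2$. Therefore $E(\pi_n(F)-\mu_\nu(F))^2\to0$, which completes the proof of $(ii)$.

\textit{Step 3.}
Let $\pi$ be the law of the path that follows $\mu_\nu$ up to time $s$ and then follows $\mu^s_{\gamma_s}$. For almost every $(x,\omega)$, the measure $\mu^s_x$ is carried by solutions, and its restriction to the times up to $t$ is a function of $x$ and $u|_{[s,t]}$. The exceptional set plays no role, since by Step 2 the law of $\gamma_s$ under $\mu_\nu$ is a.s. absolutely continuous. So the constant sequence $\pi_n=\pi$ is a causal approximation. By $(ii)$, $\pi=\mu_\nu$ a.s., which is $(iii)$. \qed

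\medskip
\textit{Proof of Theorem \ref{thm 1}.}
Define $\theta$ by \eqref{2.3}. By Step 2 above, a.s. each map $\theta_0\mapsto\theta(t)$ preserves constants and is a contraction in $L_\infty$ and in $L_2$. The measures $\mu_x$ are causal and are carried by solutions of $\dot\gamma=u(t,\gamma)$. Hence $\theta$ is a solution adapted to the filtration of $u$.

All the equations are linear and are solved by constants. So we may assume that $\theta_0$ is a probability density, and we let $\nu$ be the corresponding measure on $[0,2\pi)^d$.

\textit{Step 1.}
We prove $(ii)$. Let $\pi_n$ be the law, for fixed $\omega$, of the solution of
$$
dX_t=u_n(t,X_t)\,dt+\sqrt{2\kappa_n}\,dw_t,\quad X_0\sim\nu,
$$
where $w$ is a Wiener process. These measures form a causal approximation, and their time marginals on $\bT^d$ have densities $\theta_n(t)$. By Theorem \ref{thm 2} $(ii)$, every Fourier coefficient of $\theta_n(t)$ converges in probability to that of $\theta(t)$. These coefficients are Lipschitz in $t$ with tight constants, and $\|\theta_n(t)\|_{L_2}\le\|\theta_0\|_{L_2}$. This gives $(ii)$.

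\textit{Step 2.}
We prove uniqueness by the mollification argument of \cite[Chapter 8]{AGS}. Let $\tilde\theta$ be an adapted solution. After adding a constant and normalizing, we may assume that $\tilde\theta$ is bounded below by a positive constant and has integral one. Let $\varphi_n\ge0$ be spatial mollifiers supported in $\{|x|\le1/n\}$, and put
$$
\tilde\theta_n=\tilde\theta*\varphi_n,\quad v_n=\big((u\tilde\theta)*\varphi_n\big)/\tilde\theta_n.
$$
The field $v_n$ is adapted and smooth in $x$. It satisfies $|v_n-u|\le Kn^{-a}$ and $\partial_t\tilde\theta_n+\operatorname{div}(v_n\tilde\theta_n)=0$. Let $\pi_n$ be the law of its integral curves started from the density $\tilde\theta_n(0)$ on $[0,2\pi)^d$. This is a causal approximation with initial law $\nu$ and time marginals $\tilde\theta_n(t)$. By Theorem \ref{thm 2} $(ii)$, $\tilde\theta=\theta$ a.s.

\textit{Step 3.}
We prepare for $(iii)$ by proving a rate of convergence. Let $X^\kappa$ be the diffusion of Step 1 with $u_n=u$ and $\kappa_n=\kappa$. Let $\pi_\kappa$ be the conditional law, given $u$, of the $C^1$ path $X^\kappa-\sqrt{2\kappa}\,w$, and put $\pi_0=\mu_\nu$. Fix $t$, a smooth periodic $\phi$, and $v_0>0$. Set $F(\gamma)=\phi(\gamma_t)g(\gamma)$, where $g=1$ under $(A1)$ and
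$$
g(\gamma)=\min\Big\{1,\big(v_0^{-1}\min_r|\dot\gamma_r|-1\big)_+\Big\}
$$
under $(A2)$. The function $F$ is bounded and Lipschitz in the $C^1$ norm. We claim that, for some $q_0>1$ and all small $\kappa$,
\begin{equation}\label{4.2}
E\big(\pi_\kappa(F)-\pi_0(F)\big)^2\le N\big(\log(1/\kappa)\big)^{-q_0}.
\end{equation}

Let $\bX$ be the pair from Step 2 of the previous proof. Take $\kappa_1,\kappa_2\in\{0,\kappa\}$, and let $\tilde X^1,\tilde X^2$ be conditionally independent given $u$, with laws $\pi_{\kappa_1},\pi_{\kappa_2}$. The pair $\tilde\bX$ is causal, and
$$
\dot{\tilde X}{}^i_r=u\big(r,\tilde X^i_r+\sqrt{2\kappa_i}\,w^i_r\big)=u(r,\tilde X^i_r)+\tilde e^i_r.
$$
We use \eqref{2.1} with $a=3\alpha/4$ and $b=\beta$, and the $4/9$-H\"older continuity of $w^i$. They show that $P(\sup|\tilde e|>\kappa^{\alpha/4})\le N\kappa^q$ for every $q$. They also show that the $C^\beta$ norms of all the velocities have moments of every order, bounded uniformly in $\kappa\le1$.

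Let $J$ be the largest integer such that $\exp(-2\Lambda T)\ge\kappa^{\alpha/4}$. Then $\Lambda$ is comparable to $\log(1/\kappa)$. Consider the $J$-coupling of $\bX$ and $\tilde\bX$. By Lemma \ref{lem bounds} and \eqref{4.1}, outside an event of probability at most $N\rho^{d-1}$ all the hypotheses of Lemma \ref{lem stab} hold, except possibly the lower bound on the speed. For small $\kappa$ we have $v_0\ge1/L$. So if that lower bound fails for both pairs, then $F(X^1)F(X^2)=F(\tilde X^1)F(\tilde X^2)=0$. Otherwise the lemma applies. Consequently,
$$
\big|E\,\pi_{\kappa_1}(F)\pi_{\kappa_2}(F)-E\,\pi_0(F)^2\big|\le N\rho^{d-1}+N\kappa^{\alpha^2/16}.
$$
We have $\rho^{d-1}=\Lambda^{-q_0}$, where
$$
q_0=(d-1)\,\frac{\min(z,1)-2\delta}{1-\alpha+2\delta}.
$$
For small $\delta$ this number exceeds one. Indeed, $\min(z,1)>1-\alpha$ under $(A1)$, while $z=1-\alpha$ and $d\ge3$ under $(A2)$. Expanding the square, we obtain \eqref{4.2}.

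\textit{Step 4.}
Take $\sigma\in(1/q_0,1)$ and $\kappa_n=\exp(-n^\sigma)$. The bounds \eqref{4.2} are summable along this sequence, so $\pi_{\kappa_n}(F)\to\mu_\nu(F)$ a.s. This applies also with $\phi=1$, that is, to $F=g$. Hence a.s.
$$
\limsup_n\big|\pi_{\kappa_n}(\phi(\gamma_t))-\mu_\nu(\phi(\gamma_t))\big|\le2\sup|\phi|\,\big(1-\mu_\nu(g)\big).
$$
The right side tends to zero as $v_0\downarrow0$, because $\mu_\nu$ is carried by regular paths. The shift by $\sqrt{2\kappa}\,w_t$ changes the mean of $\phi$ by at most $N\sqrt\kappa$. Therefore $(\theta^{\kappa_n}(t),\phi)\to(\theta(t),\phi)$ a.s.

To pass from the sequence to all $\kappa$, we use the energy inequality for $\theta^\kappa-\theta^{\kappa'}$:
$$
\|\theta^\kappa(t)-\theta^{\kappa'}(t)\|^2_{L_2}\le\frac{(\kappa-\kappa')^2}{2\kappa}\int_0^T\|\nabla\theta^{\kappa'}\|^2_{L_2}\,dr\le\frac{(\kappa-\kappa')^2}{4\kappa\kappa'}\|\theta_0\|^2_{L_2}.
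$$
Since $\kappa_{n+1}/\kappa_n\to1$, it follows that a.s. $(\theta^\kappa(t),\phi)\to(\theta(t),\phi)$ as $\kappa\downarrow0$.

We take one null set for all rational $t$, all Fourier modes $\phi$, and a countable set of data whose span is dense in $L_2$. The solution operators are contractions in $L_2$, and the Fourier coefficients are Lipschitz in $t$ uniformly in $\kappa\le1$. This proves $(iii)$. \qed

\appendix
\section{Gaussian estimates}

By the Poisson summation formula, $\Phi_j$ is the periodization of the function $\ell^{\alpha-(d+z)/2}f(t/\ell^z,x/\ell)$. The Fourier transform of $f(s,\cdot)$ is smooth and is supported in a fixed annulus, and all its derivatives are $O(e^{-cs})$ for some $c>0$. Hence, for all $n,n',q$,
\begin{equation}\label{A.1}
|\partial_t^{n'}\nabla^n\Phi_j(t,x)|\le N\ell^{\alpha-(d+z)/2-n-zn'}e^{-ct/\ell^z}(1+|x|_*/\ell)^{-q}.
\end{equation}

\begin{lemma}\label{lem gauss}
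Let $\xi$ be a continuous centered Gaussian field on a unit cube of fixed dimension, and let $\Sigma$ be a subset of the cube. Assume that, for some fixed $n\ge1$ and some $\sigma\ge\ell^n$,
$$
E|\xi(y)-\xi(y')|^2\le N\ell^{-n}|y-y'|,\qquad \sup_{y\in\Sigma}E|\xi(y)|^2\le N\sigma^2.
$$
Then $P(\sup_\Sigma|\xi|>\ell^{-\delta}\sigma)\le N(q)\ell^q$ for every $q$.
\end{lemma}

\begin{proof}
By Kolmogorov's theorem, the $1/4$-H\"older seminorm of $\xi$ is at most $\ell^{-n-1}/2$ outside an event of probability $O(\ell^q)$. Take a net in $\Sigma$ of mesh $\ell^{8n+4}$ with polynomially many points. Outside that event, the supremum over $\Sigma$ exceeds the maximum over the net by at most $\sigma/2$. On the net, use the Gaussian tail bound.
\end{proof}

\textit{Proof of Lemma \ref{lem bounds}.}
All the variables range over sets whose size is bounded by a power of $1/\ell$. By \eqref{A.1} and $\rho\ge\ell$, each field in the statement satisfies the increment condition of Lemma \ref{lem gauss}. There are at most $N\ell^{-z}$ pieces in the shell $j$, so the probabilities can be summed over the pieces and over $j\ge J$. It remains to bound the variances.

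$(i)$ Since $\sum_l(\chi^l_\bx)^2=1$, for fixed $\bx$ the field $G^i_p(\cdot,\cdot,\bx)$ has the law of the part of $u_j$ generated by the window $I_p$. So \eqref{A.1} gives $E|\nabla^n_\zeta G^i_p|^2\le N\ell^{2\alpha-2n}$. In the same way, $E|\nabla u^<|^2\le N\lambda^{2\alpha-2}$.

$(ii)$ For an old piece, $t-s\ge T_j$ in \eqref{3.2}. So \eqref{A.1} supplies the factor $\exp(-c\ell^{-\delta})$, and the variances are $O(\ell^q)$ for every $q$.

$(iii)$ Let $|x^1-x^2|_*\ge3\rho$. Within distance $\rho$ of $x^i$, the function $\chi^i_\bx$ equals one, the other cutoff equals zero, and all their derivatives vanish. In the term $l=i$ of \eqref{3.2}, only the cutoff depends on $\bx$. Hence, for $|\zeta|\le\rho/2$, the $\bx$-derivative of each integrand vanishes unless the spatial argument of $\Phi_j$ is at distance at least $\rho/2$ from zero. By \eqref{A.1} and \eqref{3.1}, the variance is $O(\ell^q)$ for every $q$. For $m=1$, the right side of \eqref{3.2} does not depend on $\bx$.

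$(iv)$ By \eqref{A.1},
$$
\big|E\,\nabla_\zeta G^i_p(r,\zeta,\bx)\otimes\nabla_\zeta G^i_p(r',\zeta',\bx)\big|\le N\ell^{2\alpha-2}(1+|\zeta-\zeta'|_*/\ell)^{-2}.
$$
Since $Lh\le1$, the segment does not wrap around the torus. So the variance of the integral is at most
$$
N\ell^{2\alpha-2}\int_0^h\!\!\int_0^h\Big(1+\frac{|r-r'|}{2L\ell}\Big)^{-2}dr\,dr'\le NL\,\ell^{2\alpha-2}h\ell.
$$
We apply Lemma \ref{lem gauss} with $\sigma=\ell^{\alpha-1-\delta}\sqrt{h\ell}$. \qed

\end{document}
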